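\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fr}{\mathfrak}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\itg}{\mathrm{int}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
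\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\title{On the Plancherel decomposition of complex homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every algebraic subgroup $H$ of a complex reductive group $G$, we show that the Plancherel measure of $L^2(G/H)$ is equivalent to Lebesgue measure on one family of degenerate principal series, which is read off from the generic orbits of a Borel subgroup. When $G/H$ is not spherical, we determine $L^2(G/H)$ up to unitary equivalence. As applications, we answer two questions of Harris--Oshima in the complex case and compute the decay exponent of Benoist--Liang in the non-tempered range.
\end{abstract}

\tableofcontents

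\section{Introduction}

Let $G$ be a connected complex reductive group and $X$ be a smooth irreducible complex $G$-variety. The main example is $X=G/H$, with $H$ any algebraic subgroup. The group $G$ acts unitarily on the space $L^2(X)$ of square-integrable half-densities on $X$.

\subsection{Motivations}

\subsubsection*{The spectral decomposition}
By the work of Gelfand--Naimark and Harish-Chandra \cite{HC}, $L^2(G)$ is a Lebesgue integral of principal series representations. Gelfand--Graev \cite{GG} proposed to decompose other homogeneous spaces by comparing them with their spaces of horospheres. The general theories built since then cover symmetric spaces \cite{BS} and spherical spaces \cite{SV,DKKS}, and they require an open orbit of a minimal parabolic subgroup. Most homogeneous spaces have no such orbit, and for them the problem has remained open, cf.\ \cite[\S1]{MO}.

\subsubsection*{Partial information on the spectrum}
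Two kinds of general results are known without sphericity. The first kind measures the decay of coefficients. Benoist--Kobayashi \cite{BK1,BK2} characterized the temperedness of $L^2(G/H)$ by an inequality between rho-functions. For complex groups they showed, using a classification, that it holds iff a maximal unipotent subgroup acts generically freely \cite{BK3,BK4}. Benoist--Liang \cite{BL} expressed the exact rate of decay as a volume growth exponent, and Maeda--Oshima \cite{MO} gave a sufficient condition for $L^2(G/H)$ to embed in $L^2(G)$.

The second kind is asymptotic. For $H$ unimodular, Harris--Oshima \cite{HO} attached to $G/H$ a Levi subgroup $L$. They proved that, away from a neighborhood of the walls, the support of $L^2(G/H)$ consists of quantizations of semisimple coadjoint orbits of type $L$, and they described its asymptotic cone. They asked whether the whole support consists of such quantizations and their limits \cite[Question~2]{HO}, and whether a discrete series forces the image of the moment map to contain an open set of elliptic elements \cite[Question~1]{HO}.

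\begin{center}
\emph{Our aim is to determine the whole spectrum, with its measure class,\\ for every complex algebraic homogeneous space.}
\end{center}

\subsection{Notation and reformulation}

Fix a maximal torus $T$ and opposite Borel subgroups $B=TN$ and $\bar B$. Let $W$ be the Weyl group and $\rho$ be the half sum of the positive roots. Each root is counted once, so the linear form called $\rho$ in \cite{BL} is our $2\rho$. Let $\fr a\subset\fr t$ be the real span of the cocharacters, $\fr a^+$ be the dominant chamber, and $Y^+$ be the dominant conjugate of $Y\in\fr a$. We identify $\fr a$ with $\fr a^*$ by a rational $W$-invariant inner product. Let $K$ be a maximal compact subgroup such that $T_K=T\cap K$ is maximal compact in $T$.

The answer will be expressed through the local structure theorem.

\begin{fact}[{\cite{BLV}, \cite{Kn}, \cite[Thm 4.7]{Ti}}]\label{lst}
There are a parabolic subgroup $P=LU\supset B$ with $T\subset L$, an algebraic subgroup $[L,L]\subset L_0\subset L$, and a smooth locally closed $L$-stable subvariety $Z\subset X$ with the following properties. The map $U\times Z\to X$ is an isomorphism onto an open subset $X^\circ$. Moreover $Z\cong A\times C$, where $L$ acts by translation on the torus $A=L/L_0$ and trivially on $C$.
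\end{fact}

The groups $L$ and $L_0$ depend only on $X$ (Lemma~\ref{unique}). The variety $X$ is \emph{spherical} iff $C$ is a point. Let $\bar P=L\bar U$ be the opposite parabolic subgroup, $\rho_L$ be the half sum of the positive roots of $L$, and $\nu$ be the dominant $W$-conjugate of $\rho_L$.

\begin{definition}
For a continuous morphism $\chi:A\to\C^\times$, put $I(\chi)=\Ind_{\bar P}^G\chi$ (normalized induction). Let $\widehat A$ be the group of unitary characters of $A$ and $d\chi$ be its Haar measure. Let $\Xi_L$ be the coefficient of the $K$-fixed unit vector of $I(1)=L^2(G/\bar P)$.
\end{definition}

For $\chi\in\widehat A$, the representation $I(\chi)$ is unitary and of finite length. Induction in stages gives
\[
L^2(G/L_0\bar U)\cong\int^\oplus_{\widehat A}I(\chi)\,d\chi .
\]
The group $L_0\bar U$ is Knop's \emph{horospherical type} of $X$. Recall that two unitary representations of $G$ are \emph{quasi-equivalent} if their Plancherel measures on $\widehat G$ have the same null sets.

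\subsection{Statement of main results}

\begin{mainthm}\label{A}
The representation $L^2(X)$ is quasi-equivalent to $\int^\oplus_{\widehat A}I(\chi)\,d\chi$. If $X$ is not spherical, there is a unitary equivalence
\[
L^2(X)\;\cong\;\int^\oplus_{\widehat A}I(\chi)\otimes\ell^2(\mathbb N)\;d\chi .
\]
\end{mainthm}

For $X=G/H$, the subgroup $H$ need not be reductive, unimodular or connected.

\begin{maincor}\label{B}
Let $X=G/H$.
\begin{enumerate}
\item The support of $L^2(G/H)$ is the set of irreducible summands of the $I(\chi)$, $\chi\in\widehat A$.
\item $L^2(G/H)$ has an irreducible subrepresentation iff $H$ is parabolic.
\item $L^2(G/H)$ embeds in a multiple of $L^2(G)$ iff $L_0$ is finite.
\end{enumerate}
\end{maincor}

For $H$ unimodular, $L$ is the Levi subgroup of \cite{HO} and the generic $I(\chi)$ quantize orbits of type $L$. Thus both questions of Harris--Oshima have a positive answer for complex algebraic pairs $(G,H)$.

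\begin{example}
Let $X=\mathrm{SL}_n(\C)/\mathrm{SL}_{n-d}(\C)$ with $d\ge2$ and $n\ge2d+2$. Then $L$ has blocks of sizes $(1^d,n-2d,1^d)$, $L_0=\mathrm{SL}_{n-2d}(\C)$ and $\dim C=d^2-d$. So $L^2(X)$ is the Lebesgue integral, with infinite multiplicity, of the representations induced from all unitary characters of $\bar P$.
\end{example}

The starting point of the proof is the following estimate. It is optimal, since $I(1)$ is weakly contained in $L^2(X)$ by Theorem~\ref{A}.

\begin{mainthm}\label{C}
For all $K$-invariant $f_1,f_2\in L^2(X)$ and all $g\in G$,
\[
|\ip{gf_1,f_2}|\le\Xi_L(g)\,\|f_1\|\,\|f_2\| .
\]
\end{mainthm}

For $G$ semisimple, the exponent $\theta_{G/H}$ of \cite{BL} is the infimum of those $\theta\ge0$ for which the coefficients of compactly supported vectors are $O(e^{4(\theta-1)\rho(Y)})$ on $Ke^YK$, $Y\in\fr a^+$. By \cite{BL}, it determines the integrability and volume growth exponents.

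\begin{maincor}\label{D}
If $G\ne\{1\}$ is semisimple, then
\[
\max\Big\{\theta_{G/H},\frac12\Big\}=\frac12+\frac12\max_{Y\in\fr a^+\setminus\{0\}}\frac{\nu(Y)}{\rho(Y)} .
\]
\end{maincor}

In particular $L^2(G/H)$ is tempered iff $L=T$, that is, iff $N$ acts generically freely. This is the criterion of \cite{BK3,BK4}, which we obtain without classification.

A decay estimate usually controls only the least tempered part of a spectrum. On a complex variety it does more, because it bounds the holomorphic and the antiholomorphic exponents of the coefficients \emph{separately} (Proposition~\ref{holo}). The holomorphic exponents of an irreducible representation detect its whole infinitesimal character, and most of them violate this bound. They must therefore cancel in the direct integral. We show that such a cancellation is possible only for the unitary $I(\chi)$.

\begin{remark}
The complex structure is essential, since real spaces can have discrete series. We do not compute the multiplicities in the spherical case, and we do not give an inversion formula.
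\end{remark}

\subsection{Organization}
Section~\ref{sec2} collects background material. Section~\ref{sec3} proves Theorem~\ref{C}. Section~\ref{sec4} embeds almost every constituent of $L^2(G/H)$ in some $I(\chi)$, and Section~\ref{sec5} shows that $\chi$ is unitary. Section~\ref{sec6} identifies the measure class and completes the proofs.

\section{Analysis on complex reductive groups}\label{sec2}

We write $C_c(X)$ and $C_c^\infty(X)$ for spaces of compactly supported half-densities, and $\lesssim$ for an inequality up to a constant factor.

\subsection{Generic orbits}

\begin{lemma}\label{unique}
The groups $L$ and $L_0$ are determined by $X$, and they are the same for $X$ and for a generic $G$-orbit in $X$. The group $L$ is the same for $G/H$ and $G/H^0$.
\end{lemma}

\begin{proof}
The stabilizer of $(u,z)\in X^\circ$ in $P$ is $uL_0u^{-1}$, and its stabilizer in $N$ is the connected group $u(N\cap L)u^{-1}$. The image of the latter in $N/[N,N]$ determines $L$. The image of the former in $P/U$ is $L_0$. If an orbit $O$ meets $X^\circ$, then $Z\cap O$ gives a local structure for $O$.
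\end{proof}

By Rosenlicht's theorem and Fubini's theorem, $L^2(X)$ is a direct integral of the spaces $L^2(O)$ over generic orbits $O$.

\subsection{Holomorphic infinitesimal characters}

On smooth vectors, each $\xi\in\fr g$ acts as a sum $\xi'+\xi''$ of two commuting actions, where $\xi\mapsto\xi'$ is complex linear and $\xi\mapsto\xi''$ is antilinear. \emph{The complex enveloping algebra $\cU(\fr g)$ and its center $\cZ(\fr g)$ always act through $\xi\mapsto\xi'$.} The antiholomorphic copy of the center is denoted by $\cZ''$, and the algebra generated by both actions by $\cU(\fr g_\R)$. We use the Sobolev norms $\|v\|_j^2=\sum\|Dv\|^2$, where $D$ runs over a fixed basis of the elements of order $\le j$ in $\cU(\fr g_\R)$.

For $\lambda,\lambda'\in\fr t^*$ such that $\lambda-\lambda'$ is an algebraic character of $T$, let $(\lambda,\lambda')$ denote the character $\exp\xi\mapsto e^{\lambda(\xi)+\lambda'(\bar\xi)}$. Complex conjugation refers to $\fr a$. Put $I_B(\lambda,\lambda')=\Ind_{\bar B}^G(\lambda,\lambda')$. The algebras $\cZ(\fr g)$ and $\cZ''$ act on it with infinitesimal characters $W\lambda$ and $W\lambda'$. If $\chi:A\to\C^\times$ restricts to $(\mu,\mu')$ on $T$, then $\mu,\mu'$ are orthogonal to the roots of $L$, and
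\begin{equation}\label{incl}
I(\chi)\subset I_B(\mu+\rho_L,\mu'+\rho_L).
\end{equation}
The character $\chi$ is unitary iff $\re(\mu+\mu')=0$.

Let $\pi$ be an irreducible unitary representation and $\pi^\infty$ be its space of smooth vectors. Write $\Lambda(\pi)\subset\fr t^*$ for the $W$-orbit by which $\cZ(\fr g)$ acts. Then $\cZ''$ acts by $-\overline{\Lambda(\pi)}$. An embedding $\pi^\infty\hookrightarrow I_B(\lambda,\lambda')$ amounts to a nonzero continuous linear form on $\pi^\infty$ which transforms under $\bar B$ by $(\lambda-\rho,\lambda'-\rho)$. We use the Casselman--Wallach theorem \cite[Ch.~11]{Wa} to pass between $K$-finite and smooth vectors.

\begin{fact}\label{class}
\begin{enumerate}
\item If $\lambda\in\Lambda(\pi)$ and $\lambda(\alpha^\vee)\notin\Z_{<0}$ for all positive roots $\alpha$, then $\pi^\infty$ embeds in $I_B(\lambda,\lambda')$ for some $\lambda'$.
\item If $\pi$ contains a $K$-type $\tau$, then $|\re\Lambda(\pi)|$ is bounded in terms of $\tau$.
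\end{enumerate}
\end{fact}

Part (1) belongs to the classification of irreducible representations of complex groups, see \cite{Du} or \cite[\S\S5--6]{BG}. For (2), take the Langlands embedding, for which $\re(\lambda+\lambda')$ is dominant. Then $\lambda-\lambda'$ is a weight of $\tau$, and $|\re(\lambda+\lambda')|\le2|\rho|$ because the coefficients of $\pi$ are bounded.

\subsection{Disintegration}\label{disint}

Fix a decomposition into irreducible representations,
\[
L^2(X)=\int_\Omega^\oplus\pi_\omega\,d\omega .
\]
By the Gelfand--Kostyuchenko theorem \cite[\S\S1--2]{Be}, it is given on $C_c^\infty(X)$, for almost every $\omega$, by a nonzero continuous $G$-map $C_c^\infty(X)\to\pi_\omega^\infty$, $f\mapsto f_\omega$. We have $\|f\|_j^2=\int\|f_\omega\|_j^2\,d\omega$.

\section{Uniform decay of coefficients}\label{sec3}

In this section we prove Theorem~\ref{C}. By \eqref{incl} and the usual estimates on spherical functions \cite[\S2.3]{BL}, there is an integer $n$ such that
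\begin{equation}\label{xi}
e^{2(\nu-\rho)(Y)}\le\Xi_L(e^Y)\lesssim(1+|Y|)^ne^{2(\nu-\rho)(Y)}\qquad(Y\in\fr a^+).
\end{equation}

\subsection{A spectral radius argument}

Let $\mu_g$ be the $K$-bi-invariant probability measure on $KgK$. Theorem~\ref{C} says that $\mu_g$ has norm at most $\Xi_L(g)$ on $L^2(X)$. This statement passes to direct integrals. The next argument is that of Cowling--Haagerup--Howe \cite{CHH}.

\begin{lemma}\label{chh}
Let $\Xi$ be a positive spherical function with $\Xi(g^{-1})=\Xi(g)$. Assume that $|\ip{gf,f}|\lesssim_f\Xi(g)$ for each $f\in C_c(X)$. Then $\mu_g$ has norm at most $\Xi(g)$ on $L^2(X)$.
\end{lemma}

\begin{proof}
Integration against $\Xi$ is multiplicative on bi-invariant measures. Hence $\ip{(\mu_g^*\mu_g)^nf,f}\lesssim_f\Xi(g)^{2n}$ for all $n$. So the spectral measure of $f$ for $\mu_g^*\mu_g$ is supported in $[0,\Xi(g)^2]$, and such $f$ are dense.
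\end{proof}

\subsection{Reductive subgroups}

Let $X=G/H$ with $H$ connected and reductive. Write $F_\mu$ for the irreducible algebraic representation of $G$ with extremal weight $\mu$.

\begin{lemma}\label{git}
For some $k\ge1$, the representation $F_{2k(\rho-\rho_L)}$ has a nonzero $H$-fixed vector.
\end{lemma}

\begin{proof}
By the Borel--Weil theorem, we must show that $G/P$ has an $H$-semistable point for the anticanonical bundle. Suppose that it has none. Then the open stratum of the Kirwan--Ness stratification \cite[Thm 13.5]{Ki} has the form $H\times_{H^{\ge0}}\mathcal A$. Here $H^{\ge0}$ is the parabolic subgroup of $H$ defined by a cocharacter $\beta$, and $\mathcal A$ is open in an attracting set of $\beta$. For $p\in\mathcal A$, the limit $z=\lim_{t\to0}\beta(t)p$ lies in $\mathcal A$, and $\beta$ has positive weight on the canonical line at $z$.

Split the tangent space at $z$ as $E^-\oplus E^0\oplus E^+$ by the signs of the weights of $\beta$, and split $\fr h$ likewise. Since the stratum is open, $E^-\cong\fr h^-$. The positivity of the weight therefore reads
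\begin{equation}\label{unst}
\tr(\beta|E^+)<\tr(\beta|\fr h^+).
\end{equation}

The generic stabilizer of $H$ on $G/P$ is conjugate to the generic stabilizer $L_0$ of $P$ on $G/H$. So we may choose $p$ such that $H_p$ is reductive. As $H_p\subset H^{\ge0}$, it meets the unipotent radical $H^+$ of $H^{\ge0}$ in a normal unipotent subgroup, hence trivially.

The set of points attracted to $z$ is $H^+$-stable and $\beta$-equivariantly isomorphic to $E^+$. The exterior product of the vector fields given by a basis of $\fr h^+$ does not vanish at $p$. It is thus a nonzero element of $\C[E^+]\otimes\bigwedge E^+$ of weight $\tr(\beta|\fr h^+)$. But all weights of this space are at most $\tr(\beta|E^+)$, which contradicts \eqref{unst}.
\end{proof}

We may assume that $T$ contains a maximal torus $T_H$ of $H$. Define $\fr a_H^+$ and $\rho_H$ as for $G$.

\begin{proposition}\label{rhoineq}
For all $Y\in\fr a_H^+$, we have $2\rho_H(Y)\le(\rho+\nu)(Y^+)$.
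\end{proposition}

\begin{proof}
By \cite{PRV}, the product $F_{2k(\rho-\rho_L)}\otimes F_{2k\rho}^*$ contains $F_{-2k\rho_L}=F_{2k\nu}$. Hence $F_{2k(\rho-\rho_L)}\subset F_{2k\rho}\otimes F_{2k\nu}$, and the right-hand side has a nonzero $H$-fixed vector by Lemma~\ref{git}. Weyl's formula gives
\[
\ch F_{2k\rho}=\prod_{\alpha>0}\big(e^{-k\alpha}+e^{-(k-1)\alpha}+\dots+e^{k\alpha}\big).
\]
Restrict this to $T_H$. The factors corresponding to the roots of $H$ give the character of the self-dual irreducible $H$-module of highest weight $2k\rho_H$. The product $\Theta$ of the other factors is invariant under the Weyl group of $H$, so it is a virtual character. Its weights take values at most $2k(\rho(Y^+)-\rho_H(Y))$ on $Y$.

The existence of a fixed vector means that the $H$-module of highest weight $2k\rho_H$ has nonzero multiplicity in $\Theta\cdot\ch F_{2k\nu}$. So $2k\rho_H$ is dominated by a weight of this virtual character, and
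\[
2k\rho_H(Y)\le2k\big(\rho(Y^+)-\rho_H(Y)\big)+2k\nu(Y^+).\qedhere
\]
\end{proof}

We now apply two estimates of Benoist--Liang \cite[\S5.1 and \S4.4.1]{BL}, whose proofs are the same for reductive $G$. For $f\in C_c(G/H)$, there is a compact set $\mathsf B\subset G$ such that
\[
|\ip{gf,f}|\lesssim e^{-4\rho(Y_0)}\operatorname{vol}_H(H\cap\mathsf Bg\mathsf B)\qquad(g\in Ke^{Y_0}K,\ Y_0\in\fr a^+).
\]
Moreover, the Cartan projections $Y\in\fr a_H^+$ of the elements of $H\cap\mathsf Bg\mathsf B$ satisfy $|Y^+-Y_0|=O(1)$. The Haar measure of $H$ has density $O(e^{4\rho_H(Y)})$. Proposition~\ref{rhoineq} and \eqref{xi} therefore give
\[
|\ip{gf,f}|\lesssim e^{2(\nu-\rho)(Y_0)}\le\Xi_L(g).
\]
By Lemma~\ref{chh}, Theorem~\ref{C} holds for $G/H$.

\subsection{The general case}

We need the domination lemma of Benoist--Kobayashi \cite[\S4]{BK2}, in the form recalled in \cite[\S6.1]{BL}.

\begin{fact}\label{dom}
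Let $H$ be connected and not reductive. There is a proper parabolic subgroup $Q=MU_Q$ containing $H$ with the following property. For each $\varphi\in C_c(Q/H)$ there is $\varphi_0\in C_c(Q/H)$ such that $|\ip{mu\,\varphi,\varphi}|\le\ip{m\varphi_0,\varphi_0}$ for all $m\in M$ and $u\in U_Q$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{C}]
We argue by induction on $\dim G$. By Lemma~\ref{unique} and the inclusion $L^2(G/H)\subset L^2(G/H^0)$, we may assume that $X=G/H$ with $H$ connected. The reductive case is done, so take $Q$ as in Fact~\ref{dom}. After conjugation, $Q\supset\bar B$ and $M\supset T$.

Let $U'\subset N$ be the unipotent radical opposite to $U_Q$. Then $U'\times Q/H$ is open in $X$. A local structure of the $M$-variety $Q/H$ thus gives one of $X$, so both have the same $L$. By induction and Fact~\ref{dom}, we have $|\ip{mu\,\varphi,\varphi}|\lesssim_\varphi\Xi_L^M(m)$, where $\Xi^M_L$ is the analogue of $\Xi_L$ for $M$.

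Now $L^2(X)=\Ind_Q^GL^2(Q/H)$. An element $f\in C_c(X)$ becomes a function on $K$ whose values are all dominated by one $\varphi\in C_c(Q/H)$. Write $gk\in K\,m(gk)\,U_Q$, and let $\delta_Q$ be the modulus of $M$ acting on $U_Q$. Then
\[
|\ip{gf,f}|\lesssim\int_K\Xi_L^M(m(gk))\,\delta_Q(m(gk))^{-1/2}\,dk=\Xi_L(g),
\]
where the equality is induction in stages for $L^2(G/\bar P)$. We conclude by Lemma~\ref{chh}.
\end{proof}

\section{Asymptotics of coefficients}\label{sec4}

\subsection{The action of the center}\label{center}

Fix $Y\in\fr a$ and put $a_t=\exp(tY)$. Let $M$ be the centralizer of $Y$, with Weyl group $W_M$. Let $\fr n_Y$ be the sum of the root spaces with $\alpha(Y)<0$, and put $\rho_Y=\frac12\sum_{\alpha(Y)>0}\alpha$. Choose $\gamma>0$ such that $\alpha(Y)\le-\gamma$ for the roots of $\fr n_Y$. By moving root vectors across $a_t$, we get for $D\in\fr n_Y^k\,\cU(\fr g)$ and $t\ge0$
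\begin{equation}\label{gain}
|\ip{a_tDv,v'}|\lesssim_D e^{-k\gamma t}\|v\|_j\|v'\|_k .
\end{equation}
Here $j$ and the constant do not depend on the unitary representation.

We identify $\cZ(\fr m)$ with $\C[\fr t^*]^{W_M}$ by the Harish-Chandra isomorphism shifted by $\rho_Y$, so that $y:=Y+\rho_Y(Y)$ becomes the polynomial $\lambda\mapsto\lambda(Y)$. Then each element of $\cZ(\fr g)=\C[\fr t^*]^W$ is congruent modulo $\fr n_Y\,\cU(\fr g)$ to the element of $\cZ(\fr m)$ given by the same polynomial. For $\sigma\in\cZ(\fr m)$ and $i\ge0$, put
\begin{equation}\label{pi}
p_i(x)=\prod_{w\in W_M\backslash W}\ \prod_\beta\big(x-\sigma(w\lambda+\beta)\big),
\end{equation}
where $\beta$ runs over the weights of $\fr n_Y^{\otimes i}$. The coefficients are $W$-invariant polynomials in $\lambda$, so $p_i\in\cZ(\fr g)[x]$.

\begin{lemma}\label{kostant}
We have $p_i(\sigma)\,\fr n_Y^i\,\cU(\fr g)\subset\fr n_Y^{i+1}\cU(\fr g)$. Hence $(p_0\cdots p_{k-1})(\sigma)\in\fr n_Y^k\,\cU(\fr g)$.
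\end{lemma}

\begin{proof}
Let $E=\cU(\fr g)/\fr n_Y\cU(\fr g)$. The $\fr m$-module $\fr n_Y^i\cU(\fr g)/\fr n_Y^{i+1}\cU(\fr g)$ is a quotient of $\fr n_Y^{\otimes i}\otimes E$, and $\cZ(\fr g)$ acts on the factor $E$ through $\cZ(\fr m)$. Now $\cZ(\fr m)\otimes\cZ(\fr m)$ acts on $\fr n_Y^{\otimes i}\otimes E$, the first factor diagonally and the second on $E$. By Kostant's theorem \cite{Ko}, \cite[Thm 2.5]{BG}, a polynomial vanishing at all points $(\lambda+\beta,\lambda)$ acts by zero.
\end{proof}

Let $\pi$ be irreducible and unitary. Apply the lemma to $\sigma=y$, for the holomorphic and for the antiholomorphic action. For each $k$ we obtain a nonzero polynomial in $d/dt$ which maps $\ip{a_tv,v'}$ to $O(e^{-k\gamma t}\|v\|_j\|v'\|_j)$. Solving these equations gives the classical asymptotic expansion \cite{CM}, \cite[Ch.~15]{Wa}
\begin{equation}\label{exp}
\ip{a_tv,v'}\sim\sum_{s,i}e^{st}\,t^i\,b_{s,i}(v,v')\qquad(t\to+\infty).
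\end{equation}
The $b_{s,i}$ are continuous sesquilinear forms on $\pi^\infty$, and only finitely many are nonzero in each right half-plane.

\subsection{A subrepresentation theorem}

Let $r(a)$ denote translation by $a\in A$ on half-densities on $X^\circ=U\times A\times C$. Embedding theorems related to the next one are known for real spherical spaces \cite{KS}; see also \cite[\S5]{Kob}. We will need the additional property (2).

\begin{theorem}\label{sub}
Let $X=G/H$, let $\pi$ be irreducible and unitary, and let $\mathcal F:C_c^\infty(X)\to\pi^\infty$ be a nonzero continuous $G$-map. Then there is a continuous morphism $\chi:A\to\C^\times$ such that:
\begin{enumerate}
\item $\pi^\infty$ embeds in $I(\chi)$;
\item there is a continuous linear form $\ell$ on $\pi^\infty$ such that $\ell\circ\mathcal F$ is nonzero on $C_c^\infty(X^\circ)$ and satisfies there $\ell(\mathcal F(r(a)f))=\overline{\chi(a)}^{\,-1}\ell(\mathcal Ff)$.
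\end{enumerate}
\end{theorem}

\begin{proof}
Choose $Y$ with $M=L$ and $\fr n_Y=\fr u$. Put $\cV=\mathcal F(C_c^\infty(X^\circ))$. This space is stable under $P$ and $\cU(\fr g_\R)$. It is nonzero because the translates of $X^\circ$ cover $X$.

\step{Step 1. Some term of \eqref{exp} is nonzero on $\cV\times\pi^\infty$.}

Realize $\pi^\infty$ in the smooth sections of a homogeneous line bundle on the flag variety $\mathcal B\subset\mathbb P(F_{2\rho})$. By the Casselman--Wallach theorem, integration against a smooth density $\varphi$ with values in the dual bundle has the form $\ip{\cdot,v'}$ with $v'\in\pi^\infty$.

Let $\mathcal N\subsetneq\mathcal B$ be the common zero set of $\cV$. It is $P$-stable. If $v\in\cV$, then $gv\in\cV$ for all $g$ near the identity. So \emph{each $v\in\cV$ vanishes on a neighborhood of $\mathcal N$}.

For $x\in\mathcal B$, let $\hgt(x)$ be the largest eigenvalue of $Y$ which occurs in $x$. This function is $P$-invariant. Let $h_0$ be its minimum outside $\mathcal N$. Every $P$-orbit contains a $T$-fixed point, so there are a $T$-fixed point $w$ with $\hgt(w)=h_0$ and a vector $v\in\cV$ with $v(w)\ne0$.

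Let $x_w$ be the homogeneous coordinate along $w$. The chart $\{x_w\ne0\}$ of $\mathcal B$ is $T$-equivariantly a vector space $E^-\oplus E^0\oplus E^+$, split by the signs of the eigenvalues of $Y$. Let $\mathsf D$ be a closed polydisc centered at $w$ in this chart. Write $x_{\ge}$ for the part of $x$ with eigenvalues $\ge h_0$. On $a_t^{-1}\mathsf D$ we have $\|x_\ge\|\lesssim|x_w|$, uniformly for $t\ge0$. On $\operatorname{supp}v$ we have $\|x\|\lesssim\|x_\ge\|$, since this compact set avoids $\{x_\ge=0\}\subset\mathcal N$. Hence the sets $a_t^{-1}\mathsf D\cap\operatorname{supp}v$ lie in a fixed compact subset of the chart. In particular $x^-\mapsto v(x^-,x^0,0)$ has compact support for small $x^0$.

By the Weierstrass theorem, there is a monomial $\phi_1$ in the weight coordinates of $E^-$ and their conjugates with $\int v(x^-,0,0)\phi_1(x^-)\,dx^-\ne0$. Take $\varphi=\phi_1(x^-)\phi_2(x^-)\phi_3(x^0,x^+)$ supported in $\mathsf D$, with $\phi_2=1$ near $0$. We trivialize the line bundle $T$-equivariantly and rescale $x^-$. This gives, for some $s\in\C$ and all large $t$,
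\[
\ip{a_tv,v'}=e^{st}\int v(x^-,x^0,a_t^{-1}x^+)\,\phi_1(x^-)\,\phi_3(x^0,x^+)\,dx ,
\]
where the integral is over a fixed compact set. It converges to $\int v(x^-,x^0,0)\phi_1\phi_3\,dx$, which is nonzero for a suitable $\phi_3$. This proves Step 1.

\step{Step 2. The leading term.}

Among the forms $b_{s,i}$ which are nonzero on $\cV\times\pi^\infty$, let $b$ be one with $\re s$ maximal. Since $L$ commutes with $a_t$, the form $b$ is $L$-invariant. Moving a root vector across $a_t$ and using maximality, we find
\[
b(\fr u\,\cV,\pi^\infty)=0,\qquad b(\cV,\bar{\fr u}\,\pi^\infty)=0 .
\]
Let $\fr z$ be the center of $\fr l$. By Lemma~\ref{kostant} with $i=0$, an ideal of finite codimension in $\cU(\fr z_\R)$ maps $\cV$ into $\fr u\cV$. We may thus replace $b$ by a suitable $b(D\,\cdot,\cdot)$ with $D\in\cU(\fr z_\R)$, and assume that $b$ is a nonzero eigenvector of $\fr z$ acting on the variable in $\cV$.

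For fixed $v'$, the distribution $f\mapsto b(\mathcal Ff,v')$ on $X^\circ$ is $U$-invariant. It therefore factors through $Rf(z)=\int_Uf(u,z)\,du$. If $l\in L$ has image $a\in A$, then $R(lf)=\delta_P(l)^{1/2}R(r(a)f)$. Since $L=L_0\exp\fr z$, there is a morphism $\chi:A\to\C^\times$ such that
\[
b(lv,v')=\delta_P(l)^{1/2}\,\overline{\chi(l)}^{\,-1}\,b(v,v')\qquad(l\in L,\ v\in\cV).
\]
Choose $v\in\cV$ and $v'$ with $b(v,v')\ne0$. Then $\ell=b(\cdot,v')$ satisfies (2). The linear form $\overline{b(v,\cdot)}$ transforms under $\bar P$ by $\delta_P^{-1/2}\chi$, which gives (1).
\end{proof}

\section{From holomorphic decay to unitary parameters}\label{sec5}

This section is devoted to the following statement, in the notation of \S\ref{disint}.

\begin{theorem}\label{unitary}
Let $X=G/H$. For almost every $\omega$, every $\chi$ such that $\pi_\omega^\infty$ embeds in $I(\chi)$ is unitary.
\end{theorem}

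\subsection{Holomorphic decay}

We keep the notation of \S\ref{center}. For smooth vectors $v,v'$, with $v$ of weight $m$ under $T_K$, define for large $\re s$
\[
\cL(s;v,v')=2\int_0^\infty e^{-(2s-2\rho_Y(Y)-m(Y))t}\,\ip{a_tv,v'}\,dt .
\]
The holomorphic part of $Y$ acts on $v$ as $\frac12(Y+m(Y))$. Integration by parts therefore gives
\begin{equation}\label{ibp}
s\,\cL(s;v,v')=\cL(s;yv,v')+\ip{v,v'} .
\end{equation}

The point of the next proposition is that the half-plane does not depend on $m$. Its proof follows the method of Atiyah \cite{At} and Barlet \cite{Ba} for fiber integrals.

\begin{proposition}\label{holo}
Let $Y\ne0$ be rational and let $f,g\in C_c^\infty(X)$, with $f$ of weight $m$. Then $\cL(s;f,g)$ extends holomorphically to the half-plane $\re s>|\rho_L|\,|Y|$.
\end{proposition}

\begin{proof}
After rescaling, $Y$ is a cocharacter $z\mapsto z^Y$. Put $s_0=|\rho_L||Y|$. Fix $\psi\in C_c^\infty(\C)$, nonnegative and equal to $1$ near $0$. For arbitrary $f,g\in C_c^\infty(X)$ and $n\in\Z$, let
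\[
\mathcal M_n(s)=\int_{\C^\times}\psi(z)\,|z|^{2(s-\rho_Y(Y))}\,\bar z^{-n}\,\ip{z^{-Y}f,g}\,\Big|\frac{dz}z\Big|^2 .
\]
If $f$ has weight $m$, then $\cL$ is a constant multiple of $\mathcal M_{m(Y)}$ plus an entire function. By Theorem~\ref{C} and \eqref{xi}, the integral $\mathcal M_0(s)$ converges for real $s>s_0$.

By a partition of unity, we may write $g=g_0|\omega_1|$ and $f=f_0|\omega_2|$, where $\omega_1,\omega_2$ are algebraic volume forms on Zariski open sets containing the supports. Take the closure of $\{(x,z^Yx,z):z\ne0\}$ in $X\times X\times\C$. Let $\Gamma$ be a resolution of it which is an isomorphism over $z\ne0$ and in which $\{z=0\}$ has normal crossings. Let $q_1,q_2:\Gamma\to X$ be the projections. The forms $\Omega_i=q_i^*\omega_i\wedge dz/z$ have no zeros or poles off $\{z=0\}$ over these open sets. We have
\[
\mathcal M_n(s)=\int_\Gamma\psi(z)\,|z|^{2(s-\rho_Y(Y))}\,\bar z^{-n}\,(f_0\circ q_2)\,(\bar g_0\circ q_1)\,|\Omega_1|\,|\Omega_2| ,
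\]
and the integrand has compact support. In local coordinates where $z$ is a unit times $\prod_{i\le r}x_i^{n_i}$, this is a finite sum of integrals
\[
\int\varphi(x,s)\prod_{i\le r}|x_i|^{2b_i(s)-2}\,\bar x_i^{-nn_i}\,dx,\qquad b_i(s)=n_is+\text{(a real constant)}.
\]
Here $n_i>0$, and $\varphi$ is smooth, compactly supported and entire in $s$. The functions $b_i$ do not depend on $f_0,g_0,n$.

Take $n=0$ and nonnegative $f_0,g_0$ which are positive on the given supports. Then convergence forces $b_i(s)>0$ for all $s>s_0$. Now let $n$ be arbitrary. If $n\le0$, the integrals converge for $\re s>s_0$. If $n>0$, we integrate by parts in each $x_i$ by means of
\[
b(b+1)\cdots(b+k-1)\,|x|^{2b-2}\,\bar x^{-k}=\partial_x^k\big(|x|^{2b-2}(x/\bar x)^k\big).
\]
The last function in parentheses is locally integrable for $\re b>0$, and the factor on the left does not vanish there.
\end{proof}

\subsection{Isolating exponents}

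We need a description of $\cL$ for irreducible representations which is uniform enough to be integrated over $\Omega$.

Fix a $K$-type $\tau$ and a dominant $Y$. By Fact~\ref{class}, there is $R_0$ such that $|\re\lambda(Y)|\le R_0$ whenever $\lambda\in\Lambda(\pi)$ and $\pi$ contains $\tau$. Fix $k$ such that
\begin{equation}\label{k}
k\gamma>2\big(2R_0+2\rho_Y(Y)+|m(Y)|\big)+4\quad\text{for all weights $m$ of $\tau$}.
\end{equation}
Let $\sigma\in\cZ(\fr m)$ and $q\in\cZ(\fr m)\otimes\cZ''$. We view $q$ as a $(W_M\times W)$-invariant polynomial on $\fr t^*\times\fr t^*$. With the polynomials \eqref{pi}, put
\[
p=p_0\,(p_1\cdots p_{k-1})^2,\qquad d=\deg p,\qquad D=p'(\sigma)^{d+1}q ,
\]
where $p'$ is the derivative of $p$. In an irreducible representation $\pi$, the coefficients of $p$ become scalars. Say that $\lambda\in\Lambda(\pi)$ is \emph{selected} if $\sigma(\lambda)$ is a simple root of $p$ and $q(\lambda,-\bar\lambda)\ne0$.

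\begin{lemma}\label{res}
Let $\pi$ be an irreducible unitary representation containing $\tau$. Let $v,v'\in\pi^\infty$, where $v$ is a $T_K$-weight vector of type $\tau$.
\begin{enumerate}
\item We have
\[
\cL(s;Dv,v')=\int\frac{d\vartheta_{v,v'}(z)}{s-z}+h(s),
\]
where the complex measure $\vartheta_{v,v'}$ is carried by $\{\lambda(Y):\lambda\text{ selected}\}$ and $h$ is holomorphic on $\re s>-R_0-1$. The total variation of $\vartheta_{v,v'}$ and the supremum of $|h|$ on any compact set are $\lesssim\|v\|_j\|v'\|_j$. Here $j$ and the constants do not depend on $\pi$.
\item Let $\lambda$ be selected, and let $e$ be a linear form defining an embedding of $\pi^\infty$ in some $I_B(\lambda,\lambda')$, with $e(v)\ne0$. Then for every set $J\subset\C$ containing $\lambda(Y)$, there is $v'$ with $\vartheta_{v,v'}(J)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $m$ be the weight of $v$. Factors of polynomial growth in the infinitesimal character can be absorbed by increasing $j$, and we do so without comment.

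Let $\tilde p$ be the product $p_0\cdots p_{k-1}$ formed with $y$ in place of $\sigma$. By \eqref{ibp}, \eqref{gain}, \eqref{k} and Lemma~\ref{kostant}, for every smooth $w$ of weight $m$ the function $\tilde p(s)\cL(s;w,v')$ is holomorphic near $\re s\ge-R_0-2$. There it is $\lesssim(1+|s|)^{\deg\tilde p}\|w\|_j\|v'\|_j$. Since $\tilde p$ is monic, every function $F$ holomorphic near the disc $|z-s|\le1$ satisfies
\begin{equation}\label{div}
|F(s)|\le\max_{|z-s|=1}|\tilde p(z)F(z)| .
\end{equation}
Indeed, for $s=0$, apply the maximum principle to $F(z)\prod(1-\bar z_iz)$, where the $z_i$ are the roots of $\tilde p$.

The operator $p(\sigma)$ vanishes on $\pi^\infty/\fr n_Y^k\pi^\infty$, where $\fr n_Y$ acts holomorphically. So this space is the sum of the generalized eigenspaces of $\sigma$. Those belonging to multiple roots are killed by $p'(\sigma)^d$.

A simple root $x$ of $p$ is a simple root of $p_0$ and is not a root of $p_1\cdots p_{k-1}$. Thus $x=\sigma(\lambda_x)$ with $\lambda_x\in\Lambda(\pi)$ unique modulo $W_M$, and its eigenspace injects into $\pi^\infty/\fr n_Y\pi^\infty$. Now $\cZ(\fr m)$ is free over $\cZ(\fr g)$, and $p_0$ is the characteristic polynomial of $\sigma$. Hence all of $\cZ(\fr m)$ acts on this eigenspace by evaluation at $\lambda_x$.

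For each simple root $x$, put $v_x=\frac{p(\sigma)}{\sigma-x}\,p'(\sigma)^dq\,v$. Modulo $\fr n_Y^k\pi^\infty$ we then have
\[
Dv\equiv\sum_xv_x,\qquad(y-\lambda_x(Y))\,v_x\equiv0,\qquad v_x\equiv0\ \text{ unless $\lambda_x$ is selected}.
\]
So $\cL(s;Dv-\sum v_x,v')$ and $F_x(s)=(s-\lambda_x(Y))\cL(s;v_x,v')$ are holomorphic near $\re s\ge-R_0-2$. By \eqref{div}, on $\re s\ge-R_0-1$ they are bounded by a fixed polynomial in $|s|$ times $\|v\|_j\|v'\|_j$. The assertion follows, with $\vartheta_{v,v'}$ the sum of the masses $F_x(\lambda_x(Y))$ at the points $\lambda_x(Y)$.

(2) Put $x=\sigma(\lambda)$ and $w=\frac{p(\sigma)}{\sigma-x}Dv$. The algebra $\cZ(\fr m)$ acts on $e$ by evaluation at $\lambda$, so $e(w)\ne0$. As above, $(y-\lambda(Y))w\in\fr n_Y^k\pi^\infty$. By \eqref{gain}, this is a first order differential equation, whose solution is
\begin{equation}\label{ode}
\ip{a_tw,v'}=c(v')\,e^{bt}+O\big(e^{-k\gamma t}\|v'\|_k\big),\qquad b=2\lambda(Y)-2\rho_Y(Y)-m(Y).
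\end{equation}
The only pole of $\cL(s;w,v')$ is thus $\lambda(Y)$, with residue $c(v')$. Since $\sigma$ commutes with $a_t$, we have $\cL(s;w,v')=\cL(s;Dv,v'')$ for some $v''\in\pi^\infty$. Hence $c(v')=\vartheta_{v,v''}(J)$, and it suffices to show that $c\ne0$.

Assume that $c=0$. Take $\psi\in C_c^\infty(\exp\fr n_Y)$ of integral one and put $w_t=\pi(\psi)a_tw$. This family is bounded in $\pi^\infty$ for $t\ge0$. Indeed, each $D_1\pi(\psi)$ with $D_1\in\cU(\fr g_\R)$ is a sum of terms $\pi(\psi_i)D_i$ with $D_i$ in the enveloping algebra of the parabolic subalgebra opposite to $\fr n_Y$, and $\Ad(a_t^{-1})D_i$ stays bounded.

Applying \eqref{ode} to $v'=\pi(\psi)^*D_1^*D_1w_t$ gives $\|D_1w_t\|^2\lesssim e^{-k\gamma t}$ for every $D_1$. Therefore $|e(w_t)|\lesssim e^{-k\gamma t/2}$. But $e(w_t)=e^{bt}e(w)$, and $\re b>-k\gamma/2$ by \eqref{k}. This is a contradiction.
\end{proof}

\subsection{Absence of cancellation}

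For $\lambda\in\fr t^*$, call a root $\alpha$ \emph{integral} if $\lambda(\alpha^\vee)\in\Z$. Let $V_\lambda\subset\fr a^*$ be the span of the integral roots, and let $\lambda_\itg\in V_\lambda$ be the orthogonal projection of $\lambda$. It is a rational vector. Recall that the group $W_\lambda$ of those $w\in W$ for which $w\lambda-\lambda$ lies in the root lattice is generated by the reflections in the integral roots. In particular it fixes $V_\lambda^\perp$ pointwise.

\begin{definition}
A \emph{parameter} of $\pi$ is a pair $(\lambda,\lambda')\in\Lambda(\pi)\times(-\overline{\Lambda(\pi)})$ such that $\lambda-\lambda'$ is congruent to the $T_K$-weights of $\pi$ modulo the root lattice. Its \emph{defect} $\eta$ is the projection of $\frac12\re(\lambda+\lambda')$ to $V_\lambda^\perp$. Its \emph{flat} is the affine space
\[
\{(\lambda+\zeta,\lambda'+\zeta):\zeta\in V_\lambda^\perp\otimes\C\}.
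\]
The parameter is \emph{bad} if $\eta\ne0$ or $|\lambda_\itg|>|\rho_L|$.
\end{definition}

The set of parameters is stable under the diagonal action of $W$. For every parameter we have $V_{\lambda'}=V_\lambda$ and, since $\lambda'\in-W\bar\lambda$,
\begin{equation}\label{herm}
|\lambda'_\itg|=|\lambda_\itg| .
\end{equation}

Suppose that $\pi^\infty$ embeds in $I(\chi)$, with $\chi=(\mu,\mu')$. By \eqref{incl}, the pair $(\lambda,\lambda')=(\mu+\rho_L,\mu'+\rho_L)$ is a parameter. The roots of $L$ are integral for it, and $\rho_L$ is orthogonal to $\mu$ and $\mu'$. Hence $|\lambda_\itg|\ge|\rho_L|$, with equality iff $\mu\perp V_\lambda$, and likewise for $\lambda'$. If the parameter is not bad, it follows that $\re(\mu+\mu')=2\eta=0$.

So Theorem~\ref{unitary} reduces to the claim that \emph{almost no $\pi_\omega$ has a bad parameter}. By Theorem~\ref{sub}, we also know that $|\lambda_\itg|\ge|\rho_L|$ for all $\lambda\in\Lambda(\pi_\omega)$ and almost all $\omega$.

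\begin{proof}[Proof of Theorem~\ref{unitary}]
Suppose that the claim fails. We will choose a direction $Y$ in which a bad parameter gives an exponent that cannot cancel.

\step{Step 1. Choice of a flat.}

There is a $K$-type $\tau$ such that, for a set of $\omega$ of positive measure, $\pi_\omega$ contains $\tau$ and has a bad parameter. From now on we only consider those $\pi_\omega$ which contain $\tau$. By Fact~\ref{class}(2), their parameters have only finitely many flats.

Among the flats which belong to a bad parameter for a set of $\omega$ of positive measure, choose one of maximal dimension:
\[
\Phi=\{(\lambda,\lambda-m_0):\lambda\in\lambda_*+V^\perp\otimes\C\},\qquad\lambda_*\in V,\quad|\lambda_*|\ge|\rho_L| .
\]
Let $\Sigma$ be the set of $\lambda$ such that $(\lambda,\lambda-m_0)$ is a bad parameter of some $\pi_\omega$ and has flat $\Phi$. After discarding a null set of $\omega$, we may assume two things. First, no bad parameter has a flat of larger dimension. Second, every open set which meets $\Sigma$ contains such a $\lambda$ for a set of $\omega$ of positive measure.

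\step{Step 2. Choice of the direction.}

Let $m^\perp$ be the projection of $m_0$ to $V^\perp$. We construct a rational vector $Y=\lambda_*+\eta_1$, with $\eta_1$ orthogonal to $V$ and to $m^\perp$, a number $s_1$, and a set $J$ equal to $\{s_1\}$ or to $(s_1,\infty)$, such that:
\begin{enumerate}
\item[(i)] $s_1\ge|\lambda_*|^2$ and $s_1>|\rho_L||Y|$;
\item[(ii)] some $\lambda^0\in\Sigma$ has $\lambda^0(Y)\in J$;
\item[(iii)] every $\lambda\in\Sigma$ has $\re\lambda(Y)\le s_1$ or $\lambda(Y)\in J$.
\end{enumerate}

Each $\lambda\in\Sigma$ has the form $\lambda_*+\frac12m^\perp+\eta+i\zeta$, where $\eta$ is its defect and $\zeta\in V^\perp$. For $Y$ as above,
\begin{equation}\label{val}
\lambda(Y)=|\lambda_*|^2+\ip{\eta,\eta_1}+i\ip{\zeta,\eta_1}.
\end{equation}
Let $\eta_*$ be a vector of maximal norm in the closure of the bounded set of these defects. If $\eta_*=0$, then $|\lambda_*|>|\rho_L|$, and we take $\eta_1=0$, $s_1=|\lambda_*|^2$ and $J=\{s_1\}$.

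Assume that $\eta_*\ne0$. For $\lambda\in\Sigma$, write $\lambda-m_0=-w\bar\lambda$ with $w\in W$. Then $wV=V$, $w\zeta=\zeta$ and
\begin{equation}\label{w}
\eta-\tfrac12m^\perp=-w\big(\eta+\tfrac12m^\perp\big).
\end{equation}
Comparing norms in \eqref{w} shows that $\eta\perp m^\perp$. Pairing \eqref{w} with a vector fixed by $w$ shows that $\eta$ is orthogonal to that vector. Let $W_*$ be the set of those $w$ preserving $V$ for which $\eta_*$ satisfies \eqref{w}. Since $W$ is finite, the element $w$ attached to $\lambda$ lies in $W_*$ as soon as $\eta$ is close to $\eta_*$.

Consider the subspace of vectors orthogonal to $V$, to $m^\perp$, and to the fixed vectors of each $w\in W_*$. It is rational and contains $\eta_*$. Choose $s_1$ slightly smaller than $|\lambda_*|^2+|\eta_*|^2$. Then choose a rational $\eta_1$ in this subspace, very close to $\eta_*$, and put $J=(s_1,\infty)$.

Property (i) holds because $|\lambda_*+\eta_*|>|\rho_L|$. If $\lambda\in\Sigma$ and $\re\lambda(Y)>s_1$, then \eqref{val} and the maximality of $|\eta_*|$ force $\eta$ to be close to $\eta_*$. So $\zeta\perp\eta_1$ and $\lambda(Y)$ is real, which is (iii). Such $\lambda$ exist by the choice of $\eta_*$, which is (ii).

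After conjugating all these data by an element of $W$, we may assume that $Y$ is dominant. For $\lambda\in\Sigma$ and an integral root $\alpha$, we have $\ip{\lambda,\alpha}=\ip{Y,\alpha}$. Hence Fact~\ref{class}(1) applies to every $\lambda\in\Sigma$.

\step{Step 3. Choice of $\sigma$ and $q$.}

Fix $k$ as in \eqref{k}. Suppose that $w\lambda^0+\beta=\lambda^0$, where $\beta$ is a sum of roots of $\fr n_Y$. Then $w\in W_{\lambda^0}$, and
\[
0=\ip{w\lambda_*-\lambda_*,\lambda_*}+\beta(Y).
\]
Both terms are nonpositive. So $\beta$ is the empty sum and $w\lambda_*=\lambda_*$, whence $w\in W_M$. Thus, among the points $w\lambda^0+\beta$ occurring in $p$, only one lies in $W_M\lambda^0$. We can therefore choose $\sigma$ such that $\sigma(\lambda^0)$ is a simple root of $p$ at the infinitesimal character $W\lambda^0$.

Let $\mathcal O$ be the $(W_M\times W)$-orbit of $(\lambda^0,\lambda^0-m_0)$. Choose an invariant polynomial $q$ which is nonzero on $\mathcal O$ and vanishes on each of our finitely many flats that does not meet $\mathcal O$. Every $\lambda\in\Sigma$ close to $\lambda^0$ is then selected.

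We claim that \emph{every selected $\lambda\in\Lambda(\pi_\omega)$ has $\re\lambda(Y)\le s_1$ or $\lambda(Y)\in J$}. Complete $\lambda$ to a parameter $(\lambda,\lambda')$. Its flat meets $\mathcal O$. Conjugation by $W_M$ does not change $\lambda(Y)$, so we may assume that the flat contains a point $(\lambda^0,\lambda^1)$ with $\lambda^1=w(\lambda^0-m_0)$. Both $\lambda^0-\lambda^1=\lambda-\lambda'$ and $m_0$ are congruent to the weights of $\tau$. Hence $w\in W_{\lambda^0}$. Moreover $V_\lambda\subset V$, and $\lambda-\lambda^0=\lambda'-\lambda^1$ is orthogonal to $V_\lambda$.

Suppose first that the defect of $(\lambda,\lambda')$ is nonzero. Then $V_\lambda=V$ by the maximality of $\Phi$. So $(\lambda,w^{-1}\lambda')=(\lambda,\lambda-m_0)$ is a parameter with flat $\Phi$ and the same defect. Thus $\lambda\in\Sigma$, and (iii) applies.

Suppose next that the defect is zero. Let $\pr$ be the projection to $V\cap V_\lambda^\perp$. By \eqref{herm}, the projections of $\lambda^0$ and $\lambda^1$ to $V$ have equal norms. So do their projections $\lambda_\itg$ and $\lambda'_\itg$ to $V_\lambda$. Hence $|\pr\lambda^1|=|\pr\lambda^0|$. The vanishing of the defect gives
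\[
\re\lambda=\lambda_\itg+\tfrac12\pr(\lambda^0-\lambda^1)+\tfrac12m^\perp,\qquad\text{while}\qquad Y=\lambda_\itg+\pr\lambda^0+\eta_1 .
\]
By the Cauchy--Schwarz inequality,
\[
\re\lambda(Y)\le|\lambda_\itg|^2+|\pr\lambda^0|^2=|\lambda_*|^2\le s_1 .
\]
This proves the claim.

\step{Step 4. The contradiction.}

Let $f,g\in C_c^\infty(X)$, where $f$ is a weight vector of type $\tau$. The bounds of Lemma~\ref{res}(1) are integrable in $\omega$. Thus, for large $\re s$,
\[
\cL(s;Df,g)=\int\frac{d\vartheta(z)}{s-z}+h(s),\qquad\vartheta=\int_\Omega\vartheta_{f_\omega,g_\omega}\,d\omega ,
\]
with $h$ holomorphic on $\re s>0$. By Step 3, the finite measure $\vartheta$ is carried by the union of $\{\re z\le s_1\}$ and a bounded part of $J$. By Proposition~\ref{holo} and (i), its Cauchy transform continues holomorphically from the right to an open half-plane containing $s_1$.

It follows that $\vartheta(J)=0$. If $J=\{s_1\}$, multiply by $s-s_1$, let $s$ decrease to $s_1$, and use dominated convergence. If $J=(s_1,\infty)$, the Cauchy transform of $\vartheta|_J$ has no jump across $J$, and the Stieltjes inversion formula applies.

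Fix $f$ and put $\ell_\omega(v')=\vartheta_{f_\omega,v'}(J)$. We have shown that $\int\ell_\omega(g_\omega)\,d\omega=0$ for all $g\in C_c^\infty(X)$. For $\varphi\in C_c^\infty(G)$, the antilinear forms $\ell_\omega\circ\pi_\omega(\varphi)$ have norm $\lesssim\|f_\omega\|_j$. They define a vector of $L^2(X)$ orthogonal to $C_c^\infty(X)$, so they vanish almost everywhere. Letting $\varphi$ run through an approximate identity, we get $\ell_\omega=0$ for almost every $\omega$.

Now let $f$ run through a countable dense subset of each weight space of type $\tau$. For almost every $\omega$, the vectors $f_\omega$ span the $\tau$-isotypic part of $\pi_\omega$, and $\vartheta_{f_\omega,v'}(J)=0$ for all these $f$ and all $v'$.

On the other hand, by Steps 1--3, for a set of $\omega$ of positive measure there is a selected $\lambda\in\Sigma\cap\Lambda(\pi_\omega)$ with $\lambda(Y)\in J$. By Fact~\ref{class}(1), some linear form $e$ embeds $\pi_\omega^\infty$ in some $I_B(\lambda,\lambda')$. Since $G=\bar BK$, the form $e$ is nonzero on the $\tau$-isotypic part, hence on some $f_\omega$. This contradicts Lemma~\ref{res}(2).
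\end{proof}

\section{The Plancherel measure}\label{sec6}

\subsection{Comparison with the horospherical model}

Let $X_0=G\times_{\bar P}Z$, where $\bar U$ acts trivially on $Z$. We identify its open subset $U\times Z$ with $X^\circ$; this identification is $P$-equivariant. The translations $r(a)$ extend to $X_0$ and commute with $G$ there. They act by $\chi(a)$ on the fibers of
\[
L^2(X_0)=\int^\oplus_{\widehat A}I(\chi)\otimes L^2(C)\,d\chi .
\]
Write $\Pi$ and $\Pi_0$ for the representations on $L^2(X)$ and $L^2(X_0)$.

Let $\fr a_X$ be the real span of the cocharacters of $A$, and $\log:A\to\fr a_X$ be the logarithm of the absolute value. Let $\cC\subset\fr a_X$ be the image of the cone of those $Y\in\fr a$ with centralizer $L$ and $\fr n_Y=\fr u$. It is a nonempty open convex cone.

\begin{lemma}\label{contr}
For $D\in\cU(\fr g_\R)$, we have on $X^\circ$ a finite sum
\[
\Pi(D)=\Pi_0(D)+\sum_i\gamma_i\,D_i .
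\]
Here the differential operators $D_i$ commute with $r(A)$, and the $\gamma_i:A\to\C^\times$ are continuous morphisms such that $\log|\gamma_i|$ is negative on $\cC$.
\end{lemma}

\begin{proof}
For $\xi\in\fr g$, let $\epsilon(\xi)$ be the difference of the holomorphic vector fields defined by $\xi$ on $X$ and on $X_0$. The map $\epsilon$ is $P$-equivariant and vanishes on $\fr p$. Along $Z$, the tangent space of $X^\circ$ is $\fr u\oplus\operatorname{Lie}A\oplus TC$.

Let $\xi\in\fr g_{-\beta}$, with $\beta$ a root of $\fr u$. By equivariance under the center of $L$, each component of $\epsilon(\xi)|_Z$ is an algebraic character of $A$ times a function on $C$. On that center, this character equals $\beta+\beta'$, where $\beta'$ is zero or a root of $\fr u$. So its logarithm is negative on $\cC$.

By equivariance under $U$, every $\epsilon(\xi)$ is then a finite sum of $A$-invariant vector fields multiplied by such characters. This proves the lemma for $D\in\fr g$. The asserted form is stable under products.
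\end{proof}

\subsection{Absolute continuity}

The next argument is analogous to the subordinacy theory of Schr\"odinger operators \cite{GP}.

\begin{proposition}\label{ac}
Let $X=G/H$ and let $E\subset\widehat A$ be a null set. For almost every $\omega$, the representation $\pi_\omega$ is a summand of $I(\chi)$ for some $\chi\in\widehat A\setminus E$.
\end{proposition}

\begin{proof}
For almost every $\omega$, Theorem~\ref{sub} provides $\chi_\omega$ and $\ell_\omega$, and $\chi_\omega$ is unitary by Theorem~\ref{unitary}. So $\pi_\omega$ is a summand of $I(\chi_\omega)$. It remains to show that $\chi_\omega\notin E$. We may assume that $n=\dim A>0$.

Choose balls in $\widehat A$, with centers $\chi_i$ and radii $\varrho_i$, such that $\sum\varrho_i^n<\infty$ and each point of $E$ lies in infinitely many of them. Fix $\psi\in C_c(\cC)$ whose Fourier transform has modulus at least $1$ on the unit ball. Put
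\[
\beta_i(a)=\chi_i(a)^{-1}\varrho_i^n\,\psi(\varrho_i\log a).
\]
Then $\sum\|\beta_i\|_2^2<\infty$, and $|\int\beta_i\chi\,da|\ge1$ for $\chi$ in the $i$-th ball.

Let $f\in C_c^\infty(X^\circ)$. The characters in Lemma~\ref{contr} are bounded on the supports of the $r(\beta_i)f$, uniformly in $i$. With Young's inequality, this gives $\|r(\beta_i)f\|_j\lesssim_{f,j}\|\beta_i\|_2$ for every $j$. Hence $(r(\beta_i)f)_\omega\to0$ in $\pi_\omega^\infty$ for almost every $\omega$. This holds simultaneously for $f$ in a countable dense set. But
\[
\ell_\omega\big((r(\beta_i)f)_\omega\big)=\Big(\int\beta_i\,\chi_\omega\,da\Big)\,\ell_\omega(f_\omega),
\]
and $\ell_\omega(f_\omega)\ne0$ for one of these $f$. So $\chi_\omega$ lies in only finitely many of the balls.
\end{proof}

\subsection{Wave operators}

For the converse we use Cook's method from scattering theory \cite[\S XI.3]{RS}. The resulting maps play the role of the Bernstein morphisms of \cite{SV,DKKS}. Here $X$ need not be homogeneous.

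\begin{proposition}\label{wave}
Almost every $\chi_0\in\widehat A$ has an open neighborhood $O$ such that $\mathcal H_O=\int_O^\oplus I(\chi)\otimes L^2(C)\,d\chi$ is equivalent to a subrepresentation of $L^2(X)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of a flow.}

Each component of $\widehat A$ is an affine space over $\fr a_X^*$. On it, the infinitesimal character of $I(\chi)$ is a real polynomial map to $\fr t^*/W$ with finite fibers. It is therefore an immersion at almost every point $\chi_0$. The real and imaginary parts of its coordinates are eigenvalues of symmetric central elements of $\cU(\fr g_\R)$. So there is such an element $\Delta$ whose eigenvalue $h(\chi)$ on $I(\chi)$ satisfies $\nabla h(\chi_0)\in\cC$.

Choose a bounded neighborhood $O$ of $\chi_0$ and a function $\psi\in C_c^\infty(\cC)$ equal to $1$ near the closure of $\nabla h(O)$. Put $\psi_t(a)=\psi(t^{-1}\log a)$ for $t\ge1$. Being symmetric and central, $\Pi(\Delta)$ is essentially self-adjoint on smooth vectors. The unitary group that it generates commutes with $G$.

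\step{Step 2. Construction of an isometry.}

Let $\mathcal D\subset\mathcal H_O$ be the dense subspace of half-densities on $X^\circ$ whose Fourier transform along $A$ lies in $C_c^\infty(U\times O\times C)$. It is stable under $A$-invariant differential operators. For $f\in\mathcal D$, let $f_t=e^{it\Pi_0(\Delta)}f\in\mathcal D$, that is,
\[
f_t(u,a,c)=\int_Oe^{ith(\chi)}\,\widehat f(u,\chi,c)\,\chi(a)^{-1}\,d\chi .
\]
By non-stationary phase, $f_t$ and all its $A$-invariant derivatives have $L^2$-norm $O(t^{-2})$ on the region where $\psi_t\ne1$. On the support of $\psi_t$, the characters in Lemma~\ref{contr} are exponentially small in $t$. Hence $\psi_tf_t\in C_c^\infty(X^\circ)$ satisfies
\begin{equation}\label{cook}
\big\|\Pi(D)(\psi_tf_t)-\psi_t\,\Pi_0(D)f_t\big\|=O(t^{-2})\qquad(D\in\cU(\fr g_\R)),
\end{equation}
and $\|(\partial_t\psi_t)f_t\|=O(t^{-2})$. Taking $D=\Delta$, we see that $e^{-it\Pi(\Delta)}(\psi_tf_t)$ has an integrable derivative. So the limit
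\[
\iota f=\lim_{t\to\infty}e^{-it\Pi(\Delta)}(\psi_tf_t)
\]
exists in $L^2(X)$, and $\|\iota f\|=\|f\|$.

\step{Step 3. Equivariance.}

Let $v\in L^2(X)$ be a smooth vector. By \eqref{cook}, we have $\ip{\iota\,\Pi_0(\xi)f,v}=-\ip{\iota f,\Pi(\xi)v}$ for $\xi\in\fr g$ and $f\in\mathcal D$.

Let $g\in G$ and $u\in U$ with $gu\in U\bar P$. Join $1$ to $g$ by a smooth path $g_s$ in the connected open set $U\bar Pu^{-1}$. If the $U$-support of $f\in\mathcal D$ is close to $u$, then $\Pi_0(g_s)f\in\mathcal D$ for all $s$. The function $\ip{\iota\,\Pi_0(g_s)f,\Pi(g_s)v}$ then has derivative zero, so $\iota\,\Pi_0(g)f=\Pi(g)\,\iota f$. For fixed $g$, these $f$ span a dense subspace of $\mathcal H_O$.
\end{proof}

\subsection{Conclusion of proofs}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\mathcal E\subset\widehat G$ be a Borel set, and let $E$ be the set of $\chi\in\widehat A$ such that $I(\chi)$ has a summand in $\mathcal E$. Then $\mathcal E$ is null for $\int^\oplus I(\chi)\,d\chi$ iff $E$ is null.

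If $E$ is null, then Proposition~\ref{ac} and Lemma~\ref{unique} show that $\mathcal E$ is null for the $L^2$-space of every generic orbit, hence for $L^2(X)$. Conversely, countably many of the sets $O$ of Proposition~\ref{wave} cover almost all of $\widehat A$. So if $\mathcal E$ is null for $L^2(X)$, then $E$ is null. This is the quasi-equivalence.

If $X$ is not spherical, then $L^2(C)$ has infinite dimension. By Proposition~\ref{wave}, the multiplicity function of $L^2(X)$ is then infinite almost everywhere. Since $G$ is of type I, the measure class and the multiplicity function determine the representation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
(1) For $\varphi\in C_c^\infty(G)$, the operator $I(\chi)(\varphi)$ is norm continuous in $\chi$. So each $I(\chi)$ is weakly contained in $\int^\oplus I(\chi)\,d\chi$, and it remains to see that the set of summands is closed. Let summands of $I(\chi_n)$ converge to $\pi$. Their infinitesimal characters converge, so a subsequence of $(\chi_n)$ has a limit $\chi$. Then $\pi$ is weakly contained in $I(\chi)$, hence is one of its finitely many summands.

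(2) Only finitely many $I(\chi)$ have a given infinitesimal character. So the Plancherel measure has no atom if $\dim A>0$. If $A$ is trivial, the error terms in Lemma~\ref{contr} vanish. Then $\bar P$ fixes the points of $Z$, and $H$ is parabolic. Conversely, $L^2(G/H)$ has finite length when $H$ is parabolic.

(3) The representation $L^2(G)$ is quasi-equivalent to the integral of the principal series over $\widehat T$. If $L_0$ is finite, then $L=T$ and $\widehat A$ is open in $\widehat T$. Otherwise $\dim A<\dim T$, and only a null set of principal series share an infinitesimal character with some $I(\chi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
The inequality $\le$ follows from Theorem~\ref{C} and \eqref{xi}. Conversely, let $\theta>\max\{\theta_{G/H},\frac12\}$. Let $\Xi$ be the positive spherical function which satisfies \eqref{xi} with $(2\theta-1)\rho$ in place of $\nu$. By Lemma~\ref{chh}, the norm of $\mu_g$ on $L^2(G/H)$ is at most $\Xi(g)$. Since $I(1)$ is weakly contained in $L^2(G/H)$, we get $\Xi_L\le\Xi$. Hence $\nu\le(2\theta-1)\rho$ on $\fr a^+$.
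\end{proof}

\end{document}
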